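\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\Ibb}{\mathbb{I}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\inte}{int}
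\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Linking rigidity and singular minimizers]{Linking rigidity in finite elasticity and its application to singular minimizers and homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stored energies that blow up under extreme compression are meant to keep an elastic body from passing through itself. For the three-dimensional Ogden energies $|F|^p+|\cof F|^r+(\det F)^{-q}$ of Ball's existence theory with $p/2\le r\le p$, we show that a continuous deformation of finite energy can pull two linked material loops apart if and only if $1/p+1/r+1/q>1$.

Throughout this range, doing so can be energetically favorable. We exhibit pure displacement problems without body forces, posed on a smooth ball with a smooth diffeomorphism as boundary datum, that have a Lavrentiev gap and no smooth minimizer. For $p>3$, every global minimizer fails to be locally injective on a set of positive area, has unbounded gradient, and has a Jacobian that is not bounded away from zero. For a range of energies including $|F|^6+1/\det F$, no global minimizer satisfies the weak Euler--Lagrange equation. For these materials this settles several questions raised by Ball. As a further application, we show that the multicell formula of non-convex homogenization depends on the class of test maps once the determinant constraint is imposed.
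\end{abstract}

\maketitle

\section{Introduction}

A rigidity theorem turns a pointwise restriction on the gradient of a map into a global restriction on the map. The model case is the theorem of Liouville and Reshetnyak~\cite{Res67}, by which a Sobolev map on a domain with gradient in $SO(n)$ is a rigid motion. Christowiak and Kreisbeck~\cite{ChK20} found an asymptotic version for bodies in which stiff layers alternate with thin soft ones, and used it to homogenize high-contrast composites. They also point to the obstacles that non-convex pointwise constraints create in relaxation and homogenization. The most basic such constraint in elasticity, which their growth conditions on the soft phase exclude, is
\[
\det\nabla u>0 .
\]
Two questions underlie any variational theory with this constraint. Which global restrictions does it impose on deformations of finite energy? And can such deformations, in particular minimizers, be replaced by regular ones at little cost? We identify a topological form of rigidity, determine exactly when it holds, and show that the second question has a negative answer whenever it fails.

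We work in three dimensions with the standard polyconvex energies of Ogden type. Throughout the paper, let
\begin{align}\label{exponents}
2\le p<\infty,\qquad \frac p2\le r\le p,\qquad \frac1p+\frac1r\le 1,\qquad 0<q<\infty,
\end{align}
and
\begin{align}\label{W}
W(F)=\begin{cases} a_1|F|^p+a_2|\cof F|^r+a_3(\det F)^{-q}&\text{if }\det F>0,\\ \infty&\text{otherwise,}\end{cases}
\end{align}
with constants $a_1,a_2,a_3>0$. If $r=p/2$, we also allow $a_2=0$. The decisive quantity is
\[
m=\frac1p+\frac1r+\frac1q .
\]
For a bounded smooth domain $\Omega\subset\R^3$ and an orientation-preserving smooth diffeomorphism $u_0$ of $\R^3$, we set
\[
E(u)=\int_\Omega W(\nabla u)\dd x,\qquad 
\Acal(\Omega,u_0)=\{u\in u_0+W^{1,p}_0(\Omega;\R^3): E(u)<\infty\}.
\]
Elements of $\Acal(\Omega,u_0)$ are always extended to $\R^3$ by $u_0$, and continuity refers to this extension. It is automatic if $p>3$. The energy $E$ attains its minimum on $\Acal(\Omega,u_0)$, see~\cite{Bal77,MQY94}.

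\begin{definition}[Unlinking]
A continuous map $u:\R^3\to\R^3$ separates a pair $(\gamma_1,\gamma_2)$ of disjoint closed curves if there is a smoothly embedded closed ball $D\subset\R^3$ such that
\[
u(\gamma_1)\subset\inte D\qquad\text{and}\qquad u(\gamma_2)\cap D=\emptyset .
\]
We say that $u$ unlinks if it separates some pair with non-zero linking number.
\end{definition}

Homeomorphisms do not unlink. Since separation is stable under small uniform perturbations, neither do their locally uniform limits. Unlinking is therefore a form of interpenetration that cannot be explained by extreme compression alone. Our first main result says when finite energy rules it out.

\begin{theorem}\label{theo:rigidity}
Let $\Omega$ and $u_0$ be as above.

i) If $m\le1$, then no continuous $u\in\Acal(\Omega,u_0)$ unlinks.

ii) If $m>1$, then there is a continuous $u\in\Acal(\Omega,u_0)$ that unlinks.
\end{theorem}

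For $i)$, we transport a smoothed loop to the deformed configuration, fill it in there, and transport the filling back. The condition $m\le1$ makes the two transport operations act on dual Lebesgue spaces. For $ii)$, we construct an explicit deformation that unties a trefoil knot.

\begin{remark}\label{rem:first}
a) The usual non-interpenetration conditions do not detect unlinking. Every continuous $u\in\Acal(\Omega,u_0)$ is injective almost everywhere and has connected fibers, see~\cite{Bal81,Sve88} and Lemma~\ref{lem:basic}.

b) For $r=p/2$, the condition $m\le 1$ reads $3/p+1/q\le1$. For compressible Mooney--Rivlin materials, where $p=r=2$, it fails for every $q$.

c) Maps of $\R^3$ with connected fibers that collapse linked circles go back to Bing~\cite{Bin62}, and it is classical that a knot exterior maps onto a solid torus with degree one. The closest earlier work is by Kangasniemi and Onninen~\cite{KaO22}. They realize Bing's example by a Sobolev map whose distortion $|\nabla u|^3/\det\nabla u$ lies in $L^t_\loc$ for $t<1/2$. They also study the homology of fibers by pushing forward and pulling back differential forms, an idea that we adopt in Section~\ref{sec:rigidity}. To our understanding, $t=1/2$ is asserted there to be critical. This is not compatible with our construction, which reaches every $t<1$, see Remark~\ref{rem:Lipschitz}. We use no result from~\cite{KaO22} and give all computations explicitly.

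d) The phenomenon has no planar counterpart, as monotone Sobolev maps of planar Lipschitz domains are limits of homeomorphisms~\cite{IwO16}. The recent solution of the three-dimensional Ball--Evans problem~\cite{OAI26} concerns maps that are homeomorphisms to begin with, and does not apply to the maps in $ii)$.
\end{remark}

Very little is known about the minimizers of $E$. In his list of open problems, Ball~\cite[Problems~3--6]{Bal02} asks when they are smooth, and whether a Lavrentiev gap can occur if all deformations of finite energy are continuous. He also asks for a proof or disproof, under reasonable growth conditions, of a bound $\det\nabla u\ge\delta>0$ and of the weak Euler--Lagrange equation
\begin{align}\label{EL}
\int_\Omega DW(\nabla u):\nabla\varphi\dd x=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega;\R^3).
\end{align}
Our second main result shows that minimizers can be forced to unlink, and draws the consequences for these questions. Let $\Sing(u)$ be the set of points of $\Omega$ that have no neighborhood on which $u$ is injective.

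\begin{theorem}\label{theo:main}
Let $m>1$. There is a constant $C>0$ and, for every $\eps\in(0,1)$, a smooth domain $\Omega_\eps\subset\R^3$, with closure diffeomorphic to a closed ball, and an orientation-preserving smooth diffeomorphism $u_\eps$ of $\R^3$ such that
\begin{align}\label{gap}
\min_{\Acal(\Omega_\eps,u_\eps)}E\le C,\qquad\text{whereas}\qquad E(v)\ge C^{-1}\eps^{1-p}
\end{align}
for every continuous $v\in\Acal(\Omega_\eps,u_\eps)$ that does not unlink. The lower bound applies to all homeomorphisms in $\Acal(\Omega_\eps,u_\eps)$ and, if $q\ge1$, to all Lipschitz maps in this class.

If $\eps$ is small, then every continuous minimizer $u$, and hence every minimizer if $p>3$, unlinks and has the following properties:
\begin{itemize}
\item[$i)$] $\Hcal^2(\Sing(u))>0$;
\item[$ii)$] $\essinf_K\det\nabla u=0$ for some compact set $K\subset\Omega_\eps$;
\item[$iii)$] $|\nabla u|^p+|\cof\nabla u|^r\notin L^m_\loc(\Omega_\eps)$, so that $u$ is not locally Lipschitz in $\Omega_\eps$;
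\item[$iv)$] $DW(\nabla u)\notin L^1_\loc(\Omega_\eps;\R^{3\times3})$, so that~\eqref{EL} does not hold, provided that
\begin{align}\label{stress_range}
\frac{2(p+q)}{2pq+3p-1}+\frac{r+q}{rq+2r-1}\le1 .
\end{align}
\end{itemize}
\end{theorem}

\begin{remark}
a) All conclusions hold for every minimizer of the two energies
\[
a_1|F|^6+\frac{a_3}{\det F}\qquad\text{and}\qquad a_1|F|^4+a_2|\cof F|^4+\frac{a_3}{\det F}.
\]
These are homogeneous, isotropic, frame-indifferent and smooth where finite, and $a_3$ can be chosen so that the reference configuration is stress-free. The second one is strictly polyconvex.

b) Singular minimizers and Lavrentiev gaps are known in other situations. They occur for energies that admit discontinuous deformations, as in cavitation~\cite{Bal82} and in the neo-Hookean model~\cite{BHMR26}. For continuous deformations, Foss, Hrusa and Mizel~\cite{FHM03} found a gap in the plane, caused by a boundary singularity under mixed boundary conditions. Almi, Kr\"omer and Molchanova~\cite{AKM24} found one caused by self-contact of the free boundary. Planar minimizers with degenerating Jacobian arise for boundary data of degree two~\cite{BOP91,BeY08}. We are not aware of an earlier example of any of the conclusions of Theorem~\ref{theo:main} for an energy~\eqref{W} with $p>3$ and diffeomorphic Dirichlet data on the whole boundary.

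c) The domains $\Omega_\eps$ have a thin part. If a smooth dead load is allowed, then for $a_2=0$ and $p>3$ the same phenomena occur on every smooth domain, for instance a round ball, with linear boundary data. See Theorem~\ref{theo:load}.

d) The inequalities~\eqref{gap} and the properties $i)$ and $ii)$ persist, with the same proof, if $a_3t^{-q}$ is replaced by a convex function $\theta:(0,\infty)\to[0,\infty)$ with $\theta(t)\to\infty$ and $\theta(t)=O(t^{-q})$ as $t\to0$. This covers logarithmic barriers for all $p$ and $r$ in~\eqref{exponents}.

e) We prove nothing about the regularity of minimizers when $m\le1$, or of minimizers within the smaller class of limits of homeomorphisms. Theorem~\ref{theo:rigidity} shows that a counterexample there would need a different mechanism.
\end{remark}

The gap also affects homogenization. Under standard growth conditions, the multicell formula of Braides~\cite{Bra85} and M\"uller~\cite{Mul87} can be evaluated with Lipschitz test maps. Under determinant constraints, Conti and Dolzmann~\cite{CoD15} proved that Lipschitz test maps still give the relaxation of a homogeneous material, provided the resulting envelope is polyconvex. This is the assumption that reappears as $(H1)$ in~\cite{ChK20}. For incompressible composites, an upper bound is given in~\cite{RuS24}. In Theorem~\ref{theo:hom} we construct a composite with polyconvex phases for which injective test maps, and Lipschitz ones if $q\ge1$, overestimate the effective energy by an arbitrarily large factor.

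The idea behind Theorem~\ref{theo:main} is simple. Drill a knotted channel into a ball, but stop just before breaking through, so that a layer of thickness of order $\eps$ remains. The resulting body is still a ball, and there is a diffeomorphism that straightens the channel. As in~\cite{ChK20}, a deformation of moderate energy keeps most of the material segments across the thin layer short. It therefore acts as if the channel went all the way through, and unties a closed knot. This is impossible without unlinking, whereas the map behind Theorem~\ref{theo:rigidity}\,$ii)$ does it at a cost independent of $\eps$. Forcing singularities through an energy gap is familiar from the work of Hardt and Lin~\cite{HaL86} on harmonic maps.

\medskip
\textbf{Structure of the article.}
Section~\ref{sec:construction} contains the untying construction and the proof of Theorem~\ref{theo:rigidity}\,$ii)$. In Section~\ref{sec:rigidity} we prove a local version of Theorem~\ref{theo:rigidity}\,$i)$. Both are combined in Section~\ref{sec:minimizers} to obtain singular minimizers, and Section~\ref{sec:hom} treats periodic composites. An auxiliary map is constructed in the appendix.

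\medskip
\textbf{Notation.}
We write $\Disk\subset\C$ for the open unit disk, $\T=\R/2\pi\Z$, and $s'=s/(s-1)$. The Frobenius norm is $|\cdot|$, and $(\cof F)^TF=(\det F)\Ibb$. A smooth ball is the image of the closed unit ball of $\R^3$ under a smooth embedding. Homology and cohomology have real coefficients, and $\check H^*$ and $H^*_c$ denote \v Cech and compactly supported cohomology. We write $A\approx B$ if $A/B$ lies between two positive constants. Constants $c,C>0$ may change from line to line.

We repeatedly use the \emph{disk theorem}~\cite[Chapter~8]{Hir76}: two equally oriented smooth embeddings of a closed $3$-ball into a connected oriented $3$-manifold without boundary differ by a compactly supported diffeomorphism that is isotopic to the identity.

\section{Optimality of the exponents}\label{sec:construction}

The complement of a trefoil knot in $S^3$ is swept out by a circle of punctured tori, each of which retracts onto a graph. Collapsing every such graph to a point turns the punctured tori into disks, and hence the trefoil into an unknot. We carry this out with control of the energy.

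\begin{proposition}\label{prop:untie}
Let $m>1$. There are a continuous map $w\in W^{1,p}_\loc(\R^3;\R^3)$, a smooth embedding $\Psi:\overline\Disk\times\T\to S^3=\R^3\cup\{\infty\}$ with $\Psi(0,\pi)=\infty$, and a smooth ball $D\subset\R^3$ with the following properties:
\begin{itemize}
\item[$i)$] $w$ is the identity outside a bounded set, $W(\nabla w)\in L^1_\loc(\R^3)$, and $\det\nabla w$ is bounded;
\item[$ii)$] the curves $\gamma_z=\Psi(\{z\}\times\T)$ are trefoil knots, and $w$, extended by $w(\infty)=\infty$, is an orientation-preserving smooth embedding near the image of $\Psi$;
\item[$iii)$] $w(\gamma_z)\subset\inte D$ if $\re z\le-\frac12$, and $w(\gamma_z)\cap D=\emptyset$ if $\re z\ge\frac12$.
\end{itemize}
\end{proposition}

\begin{proof}
Until the last step, $S^3$ is the unit sphere of $\C^2$ with its round metric.

\textit{Step~1: Cutting the sphere open.}
Consider the bounded convex domain
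\[
G=\{(\vartheta,t)\in\R^2: 0<\vartheta<\tfrac\pi2,\ |t|<\pi\sin2\vartheta\}.
\]
For $(\vartheta,t,\tau)\in G\times\T$ let $\psi=t/\sin2\vartheta\in(-\pi,\pi)$, and define
\[
\Pi(\vartheta,t,\tau)=\big(\cos\vartheta\,e^{i\varphi_1},\sin\vartheta\,e^{i\varphi_2}\big),\qquad
\varphi_1=3\tau+\tfrac\psi2\sin^2\vartheta,\quad \varphi_2=2\tau-\tfrac\psi3\cos^2\vartheta .
\]
Then $2\varphi_1-3\varphi_2=\psi$, and $\varphi_1-\varphi_2-\tau$ does not depend on $\tau$. The map $(\varphi_1,\varphi_2)\mapsto(2\varphi_1-3\varphi_2,\varphi_1-\varphi_2)$ is an area-preserving automorphism of $\T^2$. Hence $\Pi$ is a diffeomorphism from $G\times\T$ onto $S^3\setminus\Sigma$, where
\[
\Sigma=\{(z_1,z_2)\in S^3: z_1^2\,\overline{z}_2^{\,3}\in(-\infty,0]\},
\]
and its Jacobian has absolute value $\sin\vartheta\cos\vartheta/\sin2\vartheta=\frac12$.

We have $|\nabla\psi|\le C/\sin2\vartheta$, and $\nabla\psi$ enters $\nabla\Pi$ only with the factors $\cos\vartheta\sin^2\vartheta$ and $\sin\vartheta\cos^2\vartheta$. Thus $\nabla\Pi$ is bounded, and so is its inverse. In particular, $\Pi$ extends continuously to $\overline G\times\T$ and maps $\partial G\times\T$ onto $\Sigma$. The curve
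\[
\tau\mapsto\Pi(\tfrac\pi4,0,\tau)=\tfrac1{\sqrt2}(e^{3i\tau},e^{2i\tau})
\]
is a trefoil knot.

\textit{Step~2: Coordinates adapted to the cut.}
Let $f(z_1,z_2)=z_1^2-z_2^3/|z_2|$, extended continuously to $S^3$. Then $f\circ\Pi=e^{2i\varphi_1}(\cos^2\vartheta-e^{-i\psi}\sin^2\vartheta)$. Setting $\psi=\pm\pi$ gives
\[
f\circ\Pi=e^{6i\tau}g\quad\text{on }\partial G\times\T,\qquad\text{where}\quad g(\vartheta,\pm\pi\sin2\vartheta)=e^{\pm i\pi\sin^2\vartheta}.
\]
The function $g$ is a Lipschitz homeomorphism from $\partial G$ onto $\partial\Disk$.

As $G$ is convex, there is a bi-Lipschitz map $\zeta$ from $\overline G$ onto $\overline\Disk$ that is affine near $(\frac\pi4,0)$ and sends this point to $0$. After a reflection, $\zeta$ and $g$ have the same winding number on $\partial G$. Hence $g=\zeta e^{i\chi}$ on $\partial G$ with a real Lipschitz function $\chi$. We extend $\chi$ to a Lipschitz function on $\overline G$ that vanishes near $(\frac\pi4,0)$. The map
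\[
\Theta:\overline G\times\T\to\overline\Disk\times\T,\qquad \Theta(x,\tau)=\big(\zeta(x)e^{6i\sigma},\sigma\big)\quad\text{with }\sigma=\tau+\tfrac16\chi(x),
\]
is bi-Lipschitz and onto, and its first component equals $f\circ\Pi$ on the boundary.

Consequently, $P=\Pi\circ\Theta^{-1}:\overline\Disk\times\T\to S^3$ is a continuous surjection with
\begin{align}\label{boundaryP}
f(P(z,\sigma))=z\qquad\text{for }|z|=1 .
\end{align}
It restricts to a locally bi-Lipschitz homeomorphism from $\Disk\times\T$ onto $S^3\setminus\Sigma$, with $\nabla P$ and $(\nabla P)^{-1}$ uniformly bounded. Moreover, $P$ is smooth near $\{0\}\times\T$ and maps this circle onto the trefoil.

\textit{Step~3: Collapsing $\Sigma$ onto a circle.}
Let $\Gamma=\{z_2=0\}\subset S^3$. We use the coordinates $(t,y)\in\T\times\C$ for the point $(e^{it},y)/\sqrt{1+|y|^2}$ of $S^3\setminus\{z_1=0\}$, so that $\Gamma=\{y=0\}$. For $0<\mu\le1$ let
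\[
Q(z,\sigma)=\frac{\big(z,(1-|z|^2)^\mu e^{\pm i\sigma}\big)}{\sqrt{|z|^2+(1-|z|^2)^{2\mu}}},\qquad (z,\sigma)\in\overline\Disk\times\T .
\]
This is a diffeomorphism from $\Disk\times\T$ onto $S^3\setminus\Gamma$. We fix the sign so that $Q\circ P^{-1}$ preserves orientation, and define
\[
w_\mu=Q\circ P^{-1}\quad\text{on }S^3\setminus\Sigma,\qquad w_\mu=(f,0)\quad\text{on }\Sigma .
\]
By~\eqref{boundaryP}, $w_\mu\circ P=Q$ on all of $\overline\Disk\times\T$. Since $P$ is a continuous surjection between compact metric spaces, $w_\mu$ is continuous.

In coordinates, $Q$ is given by $t=\arg z$ and $y=|z|^{-1}(1-|z|^2)^\mu e^{\pm i\sigma}$. With $d=1-|z|$, the singular values of $\nabla w_\mu$ at $P(z,\sigma)$ are therefore comparable to
\begin{align}\label{singular_values}
d^{\mu-1},\qquad 1,\qquad d^{\mu},
\end{align}
and $|y|\approx d^\mu$ for small $d$.

\textit{Step~4: Choice of the exponents.}
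Let $\alpha=\lambda/p$ and $\beta=\lambda/r$, where $\lambda\in(0,1)$ is so close to $1$ that $(1-\alpha-\beta)q<1$. This is possible because $m>1$. By~\eqref{exponents} we have $\alpha\le\beta\le2\alpha$ and $\alpha+\beta<1$. Fix $\eta>0$ with
\begin{align}\label{eta}
(\alpha+\eta)p<1,\quad(\beta+2\eta)r<1,\quad(1-\alpha-\beta+3\eta)q<1,\quad 3\eta<1-\alpha-\beta,
\end{align}
and put
\[
\mu=1-2\alpha+\beta\in(0,1],\qquad\kappa=\frac{\beta-\alpha}{\mu}\in[0,\tfrac12).
\]
Let $h$ be the map of Lemma~\ref{lem:snowflake} for these $\kappa$ and $\eta$. We let it act in the coordinates $(t,y)$ and extend it to $S^3$ by the identity. Set $w=h\circ w_\mu$.

At the point $w_\mu(P(z,\sigma))$, the singular values of $\nabla h$ lie between $c\,d^{\alpha-\beta+\eta}$ and $C\,d^{\alpha-\beta-\eta}$. Together with~\eqref{singular_values}, this yields
\[
|\nabla w|\le Cd^{-\alpha-\eta},\qquad|\cof\nabla w|\le Cd^{-\beta-2\eta},\qquad
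c\,d^{1-\alpha-\beta+3\eta}\le\det\nabla w\le Cd^{1-\alpha-\beta-3\eta}.
\]
The Jacobian of $P$ is bounded. So~\eqref{eta} shows that $|\nabla w|^p$, $|\cof\nabla w|^r$ and $(\det\nabla w)^{-q}$ are integrable over $S^3\setminus\Sigma$, and that $\det\nabla w$ is bounded.

The map $w$ is continuous on $S^3$ and locally Lipschitz off $\Sigma$. In a stereographic chart, $\Sigma$ lies in a proper real algebraic set, so almost every line parallel to a coordinate axis meets it in finitely many points. Hence $w$ is absolutely continuous on almost every such line, and belongs to $W^{1,p}$.

\textit{Step~5: Passage to $\R^3$.}
Let $\Psi(z,\sigma)=P(\delta z,\sigma)$ with $\delta>0$ small. Then $\Psi$ is a smooth embedding, and $w=Q\circ P^{-1}$ is a smooth embedding near its image. The real part of the first component of $w(\Psi(z,\sigma))$ has the sign of $\re z$. Thus $iii)$ holds for the spherical cap $D=\{\re z_1\le-\delta'\}$ with $\delta'>0$ small.

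Let $x_\infty=\Psi(0,\pi)$. Its image lies on the circle $\{z_1=0\}$, hence outside $D$. It has no other preimage, since $h$ maps $\{|y|\le1\}$ into itself and fixes all other points. By the disk theorem, some orientation-preserving diffeomorphism $\Xi$ of $S^3$ agrees with $w$ near $x_\infty$. We replace $w$ and $D$ by $\Xi^{-1}\circ w$ and $\Xi^{-1}(D)$, and project stereographically from $x_\infty$. Then $w$ maps $\R^3$ into itself and is the identity outside a bounded set. The round and the Euclidean metric are comparable on bounded sets, so $i)$ follows from Step~4.
\end{proof}

\begin{remark}\label{rem:Lipschitz}
For $\mu=1$ the map $w_\mu$ of Step~3 is Lipschitz, and its Jacobian is comparable to the distance from the two-dimensional set $\Sigma$. Its distortion is therefore in $L^t$ for all $t<1$. The fiber over a point $(e^{it},0)$ of $\Gamma$ consists of the six arcs on which $2\varphi_1=t$ and $3\varphi_2=t-\pi$. This is a complete bipartite graph on $2+3$ vertices, and it contains loops.
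\end{remark}

The curves $\gamma_z$ separated by $w$ have linking number zero with each other. Nevertheless, separating them requires unlinking, as the next two lemmas show.

\begin{lemma}\label{lem:cohomology}
A proper continuous map $u:\R^3\to\R^3$ unlinks if and only if $H^1(u^{-1}(\inte D))\ne0$ for some smooth ball $D$.
\end{lemma}

\begin{proof}
Let $V=u^{-1}(\inte D)$. If $H^1(V)=0$, then every closed curve in $V$ vanishes in $H_1(V)$. It therefore has linking number zero with every closed curve outside $V$.

If $H^1(V)\neq0$, take a closed curve $\gamma_1$ that is non-zero in $H_1(V)$. Choose a smooth ball $D'\subset\inte D$ with $u(\gamma_1)\subset\inte D'$, and a compact polyhedron $N$ with $u^{-1}(D')\subset N\subset V$. Then $\gamma_1$ is non-zero in $H_1(N)$. By Alexander duality, the linking pairing of $H_1(N)$ and $H_1(\R^3\setminus N)$ is non-degenerate. So $\gamma_1$ links some closed curve $\gamma_2\subset\R^3\setminus N$, and $u(\gamma_2)\cap D'=\emptyset$.
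\end{proof}

\begin{lemma}\label{lem:strands}
Let $z,z'\in\Disk\setminus\{0\}$ be distinct. Every proper continuous map $u:\R^3\to\R^3$ that separates $(\gamma_z,\gamma_{z'})$ unlinks.
\end{lemma}

\begin{proof}
We use two classical facts about the trefoil group $\mathcal G=\pi_1(\R^3\setminus\gamma_{z'})$, see~\cite{Rol76}. First, $\mathcal G/[\mathcal G,\mathcal G]\cong\Z$, and $[\mathcal G,\mathcal G]$ is free because the trefoil is fibered. Second, the fundamental group of the boundary of a tubular neighborhood injects into $\mathcal G$, because the trefoil is knotted.

By the first fact, every non-trivial subgroup of $\mathcal G$ has a non-zero homomorphism to $\Z$. Indeed, either its image in $\mathcal G/[\mathcal G,\mathcal G]$ is non-zero, or it is a non-trivial free group. By the second fact, $\gamma_z$ is non-trivial in $\mathcal G$.

Let $D$ be a ball that realizes the separation, and let $V_0$ be the component of $u^{-1}(\inte D)$ containing $\gamma_z$. Then $V_0\cap\gamma_{z'}=\emptyset$, and $\pi_1(V_0)$ has non-trivial image in $\mathcal G$. Hence $H^1(V_0)=\operatorname{Hom}(\pi_1(V_0),\R)\ne0$, and Lemma~\ref{lem:cohomology} applies.
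\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rigidity}\,$ii)$]
The map $w$ unlinks by Proposition~\ref{prop:untie}\,$iii)$ and Lemma~\ref{lem:strands}. After conjugation with a dilation and a translation, it is the identity outside a compact subset of $\Omega$. Then $u_0\circ w$ lies in $\Acal(\Omega,u_0)$ and unlinks.
\end{proof}

\section{Proof of rigidity in Theorem~\ref{theo:rigidity}}\label{sec:rigidity}

In this section, $u\in\Acal(\Omega,u_0)$ is continuous and $J=\det\nabla u$. Note that $u$ is proper. We begin with some facts that are essentially contained in~\cite{Bal81,Sve88}, and include the short proof.

\begin{lemma}\label{lem:basic}
For every Borel function $g:\R^3\to[0,\infty]$,
\begin{align}\label{change}
\int_{\R^3}g(u)\,J\dd x=\int_{\R^3}g\dd y .
\end{align}
Moreover, $u$ is injective outside a null set, and every fiber $u^{-1}(y)$ is non-empty, compact and connected.
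\end{lemma}

\begin{proof}
The rows of $\cof\nabla u$ are divergence-free, and they lie in $L^{p'}_\loc$ by~\eqref{exponents}. For every smooth vector field $\xi$, the product rule thus gives
\begin{align}\label{divergence}
\Div\big((\cof\nabla u)^T\xi(u)\big)=(\Div\xi)(u)\,J
\end{align}
in the sense of distributions. Given $g\in C_c^\infty(\R^3)$, choose $\xi$ with $\Div\xi=g$, and test~\eqref{divergence} with a cut-off function that equals $1$ on a large ball. It follows that the left-hand side of~\eqref{change} has the same value for $u$ and for $u_0$. This proves~\eqref{change} for smooth $g$, and hence in general. As $J>0$ almost everywhere, preimages of null sets are null.

By the area formula~\cite{Fed69}, there is a set $X$ of full measure such that
\begin{align}\label{area}
\int_{\R^3}\varphi\,J\dd x=\int_{\R^3}\ \sum_{x\in X\cap u^{-1}(y)}\varphi(x)\dd y
\end{align}
for all measurable $\varphi\ge0$. Comparison with~\eqref{change} shows that $X\cap u^{-1}(y)$ is a single point for almost every $y$. So $u$ is injective outside a null set.

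Let $B$ be an open round ball and $O$ a component of $u^{-1}(B)$. For $\xi\in C_c^\infty(B;\R^3)$, the restriction of $\xi(u)$ to $O$ has compact support. Hence $\int_O(\Div\xi)(u)J\dd x=0$ by~\eqref{divergence}. In view of~\eqref{area}, the number of points of $X\cap O\cap u^{-1}(y)$ is constant for almost every $y\in B$. It is positive because $\int_OJ\dd x>0$. Thus $u^{-1}(B)$ has exactly one component. Each fiber is a decreasing intersection of the compact connected sets $\overline{u^{-1}(B)}$, which proves the last claim.
\end{proof}

The next proposition is the core of the rigidity statement. Its hypotheses are local in $\Omega$, which will allow us to place the singularities of minimizers in the interior.

\begin{proposition}\label{prop:criterion}
The map $u$ does not unlink if one of the following conditions holds:
\begin{itemize}
\item[$(A)$] $|\nabla u|\,J^{-1/s'}\in L^s_\loc(\Omega)$ and $|\cof\nabla u|\,J^{-1/s}\in L^{s'}_\loc(\Omega)$ for some $s\in(1,\infty)$;
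\item[$(B)$] $\Hcal^2(\Sing(u))=0$.
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step~1: Reduction to the fibers.}
We use the Vietoris--Begle theorem~\cite[Section~6.9]{Spa66}: a closed continuous surjection between metric spaces whose fibers are connected and have $\check H^1=0$ induces an isomorphism on $\check H^1$. We apply it to the proper map $u:u^{-1}(\inte D)\to\inte D$ for a smooth ball $D$. By Lemmas~\ref{lem:cohomology} and~\ref{lem:basic}, it then suffices to show that $\check H^1(K)=0$ for every fiber $K=u^{-1}(y)$.

The space $\check H^1(K)$ is the direct limit of the de Rham cohomology of the neighborhoods of $K$. So let $\omega$ be a smooth vector field near $K$ with $\curl\omega=0$. We have to find a neighborhood $V$ of $K$ such that
\begin{align}\label{circulation}
\oint_\gamma\omega=0\qquad\text{for every closed curve }\gamma\subset V .
\end{align}

\textit{Step~2: Reduction to the interior.}
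Let $x_0=u_0^{-1}(y)$. If $x_0\notin\overline\Omega$, then $x_0$ is an isolated point of $K$. Hence $K=\{x_0\}$, and there is nothing to prove. If $x_0\in\partial\Omega$, then $x_0\in K$. In this case we subtract from $\omega$ the gradient of a smooth function and assume that $\omega=0$ near $x_0$.

For $x_0\in\overline\Omega$, let $B'$ be a small open round ball centered at $x_0$, and set $B=u_0(B')$ and $V=u^{-1}(B)$. If $B'$ is small enough, then $\omega$ is defined near $\overline V$. Since $\overline V\setminus\Omega\subset\overline{B'}\setminus\Omega$, we can also arrange that
\[
Z=\overline V\cap\supp\omega\quad\text{is a compact subset of }\Omega .
\]

It suffices to prove~\eqref{circulation} for $\gamma\subset V\cap\Omega$. If $x_0\in\Omega$, this is clear, as $V\subset\Omega$ for small $B'$. If $x_0\in\partial\Omega$, then $V\cap\partial\Omega=B'\cap\partial\Omega$ is connected for small $B'$, and $\omega=0$ near $\overline{B'}$. We may assume that $\gamma$ is transversal to $\partial\Omega$. We replace its arcs outside $\Omega$ by arcs in $B'\cap\partial\Omega$ and push these slightly into $\Omega$. This does not change the integral.

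\textit{Step~3: Conclusion under $(A)$.}
Mollifying the tangential measure of $\gamma$ gives a field $j\in C_c^\infty(V\cap\Omega;\R^3)$ with
\[
\Div j=0\qquad\text{and}\qquad\int_V\omega\cdot j\dd x=\oint_\gamma\omega .
\]
By Lemma~\ref{lem:basic} and~\eqref{area}, the relation $\tilde\jmath\circ u=J^{-1}(\nabla u)j$ defines a measurable field $\tilde\jmath$ almost everywhere. It vanishes outside the compact subset $u(\supp j)$ of $B$. From~\eqref{change} and $(A)$ we obtain
\[
\int_B|\tilde\jmath|^s\dd y=\int_V|(\nabla u)j|^sJ^{1-s}\dd x<\infty .
\]
Also $\Div\tilde\jmath=0$, because $\int\tilde\jmath\cdot\nabla\varphi\dd y=\int j\cdot\nabla(\varphi\circ u)\dd x=0$ for smooth $\varphi$.

Mollification yields divergence-free fields $\tilde\jmath_k\in C_c^\infty(B;\R^3)$ with $\tilde\jmath_k\to\tilde\jmath$ in $L^s$. As $H^2_c(B)=0$, we can write $\tilde\jmath_k=\curl A_k$ with $A_k\in C_c^\infty(B;\R^3)$. The identity
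\[
\curl\big((\nabla u)^TA_k(u)\big)=(\cof\nabla u)^T\,\tilde\jmath_k(u)
\]
holds for smooth maps, and by approximation for $u\in W^{1,2}_\loc$. The field $(\nabla u)^TA_k(u)$ has compact support in $V$, and $\curl\omega=0$. Therefore
\begin{align}\label{zero}
\int_V\omega\cdot(\cof\nabla u)^T\,\tilde\jmath_k(u)\dd x=0 .
\end{align}
On the other hand, $(\cof\nabla u)^T\tilde\jmath(u)=j$. By H\"older's inequality, \eqref{change} and $(A)$,
\[
\int_Z\big|(\cof\nabla u)^T\tilde\jmath_k(u)-j\big|\dd x\le\big\||\cof\nabla u|J^{-1/s}\big\|_{L^{s'}(Z)}\,\|\tilde\jmath_k-\tilde\jmath\|_{L^s(B)}\to0 .
\]
Passing to the limit in~\eqref{zero} gives $\int_V\omega\cdot j\dd x=0$, which is~\eqref{circulation}.

\textit{Step~4: Conclusion under $(B)$.}
Consider the open set $R=(V\cap\Omega)\setminus\Sing(u)$. Almost every translate of a polygon misses a given $\Hcal^2$-null set, so we may assume that $\gamma\subset R$.

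Each point of $R$ is isolated in its fiber, and is therefore the whole fiber. By invariance of domain, $u$ maps $R$ homeomorphically onto an open set $u(R)\subset B$, and $u^{-1}(u(R))=R$. As $u:V\to B$ is proper, pull-back by $u$ commutes with extension by zero. Hence the composition
\[
H^2_c(u(R))\xrightarrow{\ \cong\ }H^2_c(R)\longrightarrow H^2_c(V)
\]
factors through $H^2_c(B)=0$, and the second arrow is zero. By Poincar\'e duality, this arrow is the map $H_1(R)\to H_1(V)$ induced by inclusion. So $\gamma$ vanishes in $H_1(V)$, and~\eqref{circulation} follows.
\end{proof}

Theorem~\ref{theo:rigidity}\,$i)$ is the case $(\bar p,\bar r,\bar q)=(p,r,q)$ of the following corollary.

\begin{corollary}\label{cor:local}
Let $\bar p,\bar r,\bar q\in(1,\infty)$ satisfy $1/\bar p+1/\bar r+1/\bar q\le1$. If
\[
|\nabla u|^{\bar p}+|\cof\nabla u|^{\bar r}+J^{-\bar q}\in L^1_\loc(\Omega),
\]
then $u$ does not unlink.
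\end{corollary}

\begin{proof}
The positive numbers $(1/\bar p+1/\bar q)/(1+1/\bar q)$ and $(1/\bar r+1/\bar q)/(1+1/\bar q)$ have sum at most $1$. Choose $s\in(1,\infty)$ such that they are bounded by $1/s$ and $1/s'$, respectively. This is equivalent to
\[
\frac1{\bar p}+\frac1{s'\bar q}\le\frac1s\qquad\text{and}\qquad\frac1{\bar r}+\frac1{s\bar q}\le\frac1{s'} .
\]
Now $(A)$ follows from H\"older's inequality.
\end{proof}

\section{Singular minimizers}\label{sec:minimizers}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $w$, $\Psi$ and $D$ be as in Proposition~\ref{prop:untie}.

\textit{Step~1: The data and the upper bound.}
By rounding the edges of a cylinder, we find a compact convex set $Z_\eps\subset\C\times\R$ with smooth boundary such that
\[
\{|z|\le\tfrac34\}\times[\eps,2\pi-\eps]\subset Z_\eps\subset\overline\Disk\times[\eps,2\pi-\eps].
\]
Then $\Psi(Z_\eps)$ is a smooth ball in $S^3$, and it contains a neighborhood of $\infty$ that does not depend on $\eps$. We set
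\[
\Omega_\eps=S^3\setminus\Psi(Z_\eps).
\]
These domains lie in a fixed bounded subset of $\R^3$. By the disk theorem, a diffeomorphism of $S^3$ takes $\Psi(Z_\eps)$ to a hemisphere, so $\overline{\Omega_\eps}$ is a smooth ball.

We apply the disk theorem once more, to the embeddings $\Psi$ and $w\circ\Psi$ of $Z_\eps$. It provides an orientation-preserving diffeomorphism $u_\eps$ of $S^3$ with $u_\eps=w$ on $\Psi(Z_\eps)$. Being the identity near $\infty$, it restricts to a diffeomorphism of $\R^3$. By construction $w\in\Acal(\Omega_\eps,u_\eps)$, and the first inequality in~\eqref{gap} follows from Proposition~\ref{prop:untie}\,$i)$.

\textit{Step~2: The lower bound in the thin layer.}
The layer $\Lambda_\eps=\Psi(\Disk\times(-\eps,\eps))$ is contained in $\Omega_\eps$, and $|\Lambda_\eps|\le C\eps$. Let
\[
A_\pm=\{z\in\C:|z|\le\tfrac34,\ \pm\re z\ge\tfrac12\},
\]
and let $\delta>0$ be the distance between $\partial D$ and the compact set $w(\Psi((A_-\cup A_+)\times\T))$. It does not depend on $\eps$.

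Suppose that $v\in\Acal(\Omega_\eps,u_\eps)$ is continuous and does not unlink. For $z\in A_-\cup A_+$, let $\ell(z)$ be the length of the arc $\sigma\mapsto v(\Psi(z,\sigma))$, $|\sigma|\le\eps$. On the rest of $\gamma_z$, including the endpoints of this arc, we have $v=w$. If there were $z\in A_-$ and $z'\in A_+$ with $\ell(z)<\delta$ and $\ell(z')<\delta$, then $v$ would separate $(\gamma_z,\gamma_{z'})$, contrary to Lemma~\ref{lem:strands}. Hence $\ell\ge\delta$ on all of $A_-$ or on all of $A_+$.

For almost every $z$ we have $\ell(z)=\int_{-\eps}^\eps|\partial_\sigma(v\circ\Psi)|\dd\sigma$. Integration in $z$ gives $\int_{\Lambda_\eps}|\nabla v|\dd x\ge c$, with $c$ independent of $\eps$ and $v$. By H\"older's inequality,
\[
E(v)\ge a_1|\Lambda_\eps|^{1-p}\Big(\int_{\Lambda_\eps}|\nabla v|\dd x\Big)^p\ge c\,\eps^{1-p}.
\]
This proves~\eqref{gap}. Homeomorphisms do not unlink by Lemma~\ref{lem:cohomology}. If $q\ge1$, Lipschitz maps of finite energy satisfy $(A)$ with $s=2$, so they do not unlink either.

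\textit{Step~3: Proof of $i)$ and $ii)$.}
Let $\eps$ be so small that the lower bound in~\eqref{gap} exceeds the upper one, and let $u$ be a continuous minimizer. Then $u$ unlinks, so both conditions of Proposition~\ref{prop:criterion} fail. The failure of $(B)$ is $i)$. If $J=\det\nabla u$ were locally bounded away from zero, then $(A)$ would hold with $s=p$, because $p'\le r$. This proves $ii)$.

\textit{Step~4: Proof of $iii)$.}
We use inner variations, as in~\cite{BOP91,Bal02}. Since $\cof$ and $\det$ are multiplicative, $|W(FA)-W(F)|\le C|A-\Ibb|\,W(F)$ for $\det F>0$ and $A$ near $\Ibb$. By dominated convergence, the function $t\mapsto E(u\circ(\mathrm{id}+t\varphi)^{-1})$ can be differentiated at $t=0$ for every $\varphi\in C_c^\infty(\Omega_\eps;\R^3)$. Minimality gives
\[
\Div\big(W(\nabla u)\Ibb-(\nabla u)^TDW(\nabla u)\big)=0\qquad\text{in }\Omega_\eps .
\]
The last term of~\eqref{W} contributes $a_3(1+q)J^{-q}\,\Ibb$ to this tensor. Hence
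\begin{align}\label{pressure}
\nabla(J^{-q})=\Div\mathcal T\qquad\text{with}\quad|\mathcal T|\le C\big(|\nabla u|^p+|\cof\nabla u|^r\big).
\end{align}
Suppose that $iii)$ fails, so that $\mathcal T\in L^m_\loc$. Then $\Delta(J^{-q})=\Div\Div\mathcal T$, and since $m>1$, the Calder\'on--Zygmund estimate and Weyl's lemma give $J^{-q}\in L^m_\loc(\Omega_\eps)$. Corollary~\ref{cor:local} now applies with the exponents $(mp,mr,mq)$. This contradicts the fact that $u$ unlinks.

\textit{Step~5: Proof of $iv)$.}
The derivatives of the first two terms of~\eqref{W} are bounded by $C|F|^{p-1}$ and $C|\cof F|^{r-1}|F|$. Both are integrable at $F=\nabla u$, because $r\le p$. So if $DW(\nabla u)$ is locally integrable, then so is
\[
S=|\cof\nabla u|\,J^{-q-1}.
\]
If $\lambda_1\ge\lambda_2\ge\lambda_3$ are the singular values of $\nabla u$, then $(\lambda_1\lambda_2)^2\ge\lambda_1J$. Therefore $|\nabla u|^{1/2}J^{-q-1/2}\le CS$.

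By~\eqref{stress_range}, there is $s\in(1,\infty)$ such that the two fractions in~\eqref{stress_range} are bounded by $1/s$ and $1/s'$, respectively. With
\[
\nu_1=\frac{2}{(2q+1)s'}\in(0,2),\qquad\nu_2=\frac1{(q+1)s}\in(0,1),
\]
these two bounds are equivalent to
\[
\nu_1+\frac{1-\nu_1/2}{p}\le\frac1s\qquad\text{and}\qquad\nu_2+\frac{1-\nu_2}{r}\le\frac1{s'} .
\]
Moreover,
\[
|\nabla u|J^{-1/s'}\le CS^{\nu_1}|\nabla u|^{1-\nu_1/2},\qquad|\cof\nabla u|J^{-1/s}=S^{\nu_2}|\cof\nabla u|^{1-\nu_2}.
\]
H\"older's inequality yields $(A)$, a contradiction. Thus $DW(\nabla u)\notin L^1_\loc$. In particular, the integrand in~\eqref{EL} fails to be integrable for a suitable test function that is linear on a large compact subset of $\Omega_\eps$.
\end{proof}

With a body force, the shape of the reference configuration plays no role.

\begin{theorem}\label{theo:load}
Let $a_2=0$, $r=p/2$, $p>3$ and $m>1$, and let $\Omega\subset\R^3$ be any bounded smooth domain. There is $f\in C_c^\infty(\Omega;\R^3)$ such that the following holds for all large $\lambda$. The minimum of
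\[
E_\lambda(u)=E(u)-\lambda^{p-1}\int_\Omega f\cdot u\dd x
\]
on $\Acal(\Omega,\lambda\,\mathrm{id})$ is strictly smaller than the infimum over the maps that do not unlink, and every minimizer has the properties $i)$--$iv)$ of Theorem~\ref{theo:main} in $\Omega$.
\end{theorem}

\begin{proof}
Let $w\in\Acal(\Omega,\mathrm{id})$ unlink. As $p>3$, there is $\delta>0$ such that every $v\in\Acal(\Omega,\mathrm{id})$ with $\|\nabla v-\nabla w\|_{L^p}<\delta$ unlinks. Recall that for some $c_p>0$ and all matrices $A$ and $B$,
\[
|A|^p\ge|B|^p+p|B|^{p-2}B:(A-B)+c_p|A-B|^p .
\]
Since $C_c^\infty$ is dense in the dual of $W_0^{1,p}$, we can choose $f\in C_c^\infty(\Omega;\R^3)$ with
\[
\Big|\int_\Omega a_1p|\nabla w|^{p-2}\nabla w:\nabla\varphi-f\cdot\varphi\dd x\Big|\le\tfrac12a_1c_p\delta^{p-1}\|\nabla\varphi\|_{L^p}
\]
for all $\varphi\in W^{1,p}_0(\Omega;\R^3)$. The functional $I(v)=\int_\Omega a_1|\nabla v|^p-f\cdot v\dd x$ then satisfies $I(v)\ge I(w)+\frac12a_1c_p\delta^p$ whenever $v\in\Acal(\Omega,\mathrm{id})$ does not unlink. Because
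\[
\lambda^{-p}E_\lambda(\lambda v)=I(v)+a_3\lambda^{-p-3q}\int_\Omega(\det\nabla v)^{-q}\dd x,
\]
the competitor $\lambda w$ establishes the gap for large $\lambda$.

Thus all minimizers unlink, and Steps~3--5 of the previous proof apply. The only change is an additional term in~\eqref{pressure}, which is a constant multiple of $(\nabla u)^Tf=\nabla(u\cdot f)-(\nabla f)^Tu$. As $u$ is bounded, this term is the divergence of a bounded field.
\end{proof}

\section{Homogenization under the determinant constraint}\label{sec:hom}

Let $p>3$ and $m>1$, and choose $a_3$ such that $t\mapsto W(t\Ibb)$ is minimal at $t=1$. By the inequality of arithmetic and geometric means, $W_0=W-W(\Ibb)$ is non-negative and vanishes exactly on $SO(3)$.

We consider a soft matrix reinforced by a periodic array of stiff, prestrained, knotted rings. Take $w$ and $\Psi$ from Proposition~\ref{prop:untie}, and let $T=\Psi(A\times\T)$, where $A\subset\Disk\setminus\{0\}$ is a smoothly embedded closed disk containing $\pm\frac34$. After a dilation and a translation, we may assume that $T$ and $\{w\neq\mathrm{id}\}$ lie in the interior of a closed round ball $B_*\subset Y=(0,1)^3$ concentric with $Y$. For a contrast parameter $M\ge1$ we define
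\[
W_M(y,F)=\begin{cases}M\,W_0\big(F\,\nabla w(y)^{-1}\big)&\text{if }y\in T,\\ W_0(F)&\text{if }y\in Y\setminus T,\end{cases}
\]
extended periodically in $y$. This density is polyconvex and frame-indifferent, and $1+W_M\approx W$ for fixed $M$. For $\det F>0$, the associated multicell formula is
\[
W_{\rm hom}(F)=\inf_{k\in\N}\ \inf\Big\{k^{-3}\int_{kY}W_M(y,\nabla u)\dd y:\ u\in Fy+W^{1,p}_0(kY;\R^3)\Big\}.
\]
Let $W^*_{\rm hom}(F)$ be the same infimum restricted to maps that do not unlink when extended by $Fy$. This class contains all homeomorphisms. By Proposition~\ref{prop:criterion}, applied on a ball containing $kY$, it also contains all Lipschitz test maps of finite energy if $q\ge1$.

\begin{theorem}\label{theo:hom}
There is $c_0>0$ such that $W^*_{\rm hom}(F)\ge c_0M$ for all $M\ge1$ and all $F$ with $\det F>0$. If in addition all singular values of $F$ are at least $1$, then $W_{\rm hom}(F)$ is bounded independently of $M$.
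\end{theorem}

\begin{proof}
\textit{Step~1: Upper bound.}
The parallelepiped $FY$ contains a translate of $B_*$. By the disk theorem, there is a diffeomorphism $\varphi$ of $\R^3$ that equals $Fy$ outside a compact subset of $Y$ and is a translation on $B_*$. The fibers of $w$ are connected by Lemma~\ref{lem:basic}, so $w(B_*)\subset B_*$. Hence the test map $\varphi\circ w$ has gradient $\nabla w$ on $T$. It has zero energy on $T$, and its energy on $Y\setminus T$ is finite and independent of $M$.

\textit{Step~2: Lower bound.}
By periodicity, it suffices to find $c_0>0$ such that
\[
\int_TW_0\big(\nabla u\,(\nabla w)^{-1}\big)\dd y\ge c_0
\]
for every proper $u\in W^{1,p}_\loc(\R^3;\R^3)$ that does not unlink. Suppose that the integral tends to zero along a sequence $u_k$ of such maps. After adding constants and passing to a subsequence, $u_k\circ(w|_T)^{-1}$ converges on $w(T)$ weakly in $W^{1,p}$ and uniformly. By lower semicontinuity of polyconvex integrals, the gradient of the limit lies in $SO(3)$ almost everywhere. So the limit is a rigid motion $\rho$ by Reshetnyak's theorem.

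Thus $u_k\to\rho\circ w$ uniformly on $T$. By Proposition~\ref{prop:untie}\,$iii)$, $u_k$ separates $(\gamma_{-3/4},\gamma_{3/4})$ for large $k$. This contradicts Lemma~\ref{lem:strands}.
\end{proof}

\begin{remark}
Repeating the test map of Step~1 with period $\eps$ gives a sequence that converges uniformly to $Fx$, with energy per unit volume bounded independently of $\eps$ and $M$. For large $M$, the multicell formula over homeomorphisms is therefore not the density of the $\Gamma$-limit of $\int_\Omega W_M(x/\eps,\nabla u)\dd x$ on $W^{1,p}$. The same holds for the formula over Lipschitz maps if $q\ge1$. In the high-contrast scaling $M=\eps^{-\alpha}$ of~\cite{ChK20}, the restricted cell energy diverges as $\eps\to0$, while the unrestricted one stays bounded.
\end{remark}

\appendix
\section{An auxiliary stretching map}

The following map stretches a neighborhood of a circle almost equally in all directions, at a rate that diverges near the circle. Snowflake maps of this type are well known, see for example~\cite{DaT99}. We need one that is smooth off the circle, and obtain it by iterating a helix.

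\begin{lemma}\label{lem:snowflake}
Let $0\le\kappa<\frac12$ and $\eta>0$. There is a continuous map $h:\T\times\C\to\T\times\C$ that is the identity on $\{|y|\ge1\}$, maps $\{|y|\le1\}$ into itself, and is an injective, orientation-preserving, smooth local diffeomorphism on $\{y\ne0\}$. For $0<|y|\le1$, all singular values of $\nabla h(t,y)$ lie between $c|y|^{-\kappa+\eta}$ and $C|y|^{-\kappa-\eta}$.
\end{lemma}

\begin{proof}
For $\kappa=0$ take the identity. Otherwise, let $N$ be a large integer and $L=\lceil N^{1/\kappa}\rceil$, so that $L\ge4N^2$. Write $U_k=\{|y|\le L^{-k}\}$.

\textit{Step~1: One helix.}
With $ye^{-iNt}=\xi_1+i\xi_2$, define for $\lambda\in[0,1]$
\[
e_\lambda(t,y)=\Big(t-\lambda N\xi_2,\ \big(\tfrac\lambda2+(1-\lambda+\lambda N)\xi_1+i(1-\lambda)\xi_2\big)e^{iNt}\Big).
\]
Then $e_0$ is the identity and $e_1(t,y)=(t-N\xi_2,Re^{iNt})$, where $R=\frac12+N\xi_1\in[\frac14,\frac34]$ on $U_1$.

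The map $e_1$ is injective on $U_1$. Indeed, its second component determines $\xi_1$, and it determines $t$ modulo $2\pi/N$. The first component then determines $t$ and $\xi_2$, because $|N\xi_2|\le1/(4N)$.

With respect to the variables $(t,\xi_1,\xi_2)$ and the axial, radial and angular unit vectors in the target, the derivative of $e_1$ is
\[
N\begin{pmatrix}1/N&0&-1\\0&1&0\\R&0&0\end{pmatrix}.
\]
The matrix in parentheses is bounded and has determinant $R$. The change of variables $(t,y)\mapsto(t,\xi_1,\xi_2)$ has determinant $1$ and bounded derivative on $U_1$, since $N|y|\le1$. Hence the singular values of $\nabla e_1$ on $U_1$ lie in $[N/C_0,C_0N]$ with an absolute constant $C_0$.

Each $e_\lambda$ embeds the circle $\{y=0\}$ into $\T\times\Disk$, and its Jacobian along this circle is
\[
(1-\lambda+\lambda N)(1-\lambda+\tfrac12\lambda^2N^2)>0 .
\]
So all $e_\lambda$ embed a common thin tube around the circle. Shrinking $U_1$ radially into this tube, applying $e_\lambda$, and undoing the shrinking gives an isotopy of embeddings of $U_1$ into $\T\times\Disk$ from the inclusion to $e_1$.

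By the isotopy extension theorem~\cite[Chapter~8]{Hir76}, this isotopy is induced by a compactly supported ambient isotopy of $\T\times\Disk$. Let $H$ be its final map, extended by the identity and lifted to $\R\times\C$. Then $H$ is a diffeomorphism that commutes with $t\mapsto t+2\pi$, is the identity for $|y|\ge1$, and lifts $e_1$ on $U_1$.

\textit{Step~2: Iteration.}
Since $L$ is an integer, $H_k(t,y)=L^{-k}H(L^kt,L^ky)$ descends to a diffeomorphism of $\T\times\C$. It maps $U_k$ onto itself and is the identity elsewhere. On $U_{k+1}$ its singular values lie in $[N/C_0,C_0N]$.

Let $h_k=H_0\circ\dots\circ H_k$. By the chain rule, the singular values of $\nabla h_{k-1}$ on $U_k$ lie in $[(N/C_0)^k,(C_0N)^k]$. As $H_k$ moves points by at most $CL^{-k}$, we obtain
\[
|h_k-h_{k-1}|\le C(C_0N/L)^k .
\]
Here and below, $C$ may depend on $N$, but not on $k$. For large $N$ we have $C_0N<L$, so $h_k$ converges uniformly to a continuous map $h$. It maps $U_0$ into itself and agrees with the diffeomorphism $h_k$ outside $U_{k+1}$.

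On $U_k\setminus U_{k+1}$ we have $|y|\approx L^{-k}$, and the singular values of $\nabla h$ lie between $C^{-1}(N/C_0)^k$ and $C(C_0N)^k$. Since $\log(C_0^{\pm1}N)/\log L\to\kappa$ as $N\to\infty$, the claimed bounds hold once $N$ is large enough.
\end{proof}

\end{document}
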